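# The Gross–Kohnen–Zagier theorem in higher rank.

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Gross, Kohnen and Zagier [G-K-Z] proved that the Heegner points of an elliptic curve $E/\mathbf Q$ lie on a line, and that their positions on it are Fourier coefficients of a modular form of weight $3/2$. Borcherds [B] extended the modularity to orthogonal modular varieties of every dimension. Neither theorem sees the rational points once the rank exceeds one, because the Heegner points then vanish (compare [B, example 5.2]). We prove a version modulo $p^k$ that survives in every rank; see theorem 5.3 and examples 6.2 and 6.3. It says that the Selmer groups of the quadratic twists $E^D$ are themselves the Fourier coefficients of a vector valued cusp form of weight $3/2$.

To make a Selmer group into a coefficient, drop its local conditions at finitely many auxiliary primes. Its image in the local cohomology at those primes is a maximal isotropic submodule of a quadratic space that does not depend on $D$. Such a submodule is determined by a pure spinor, and we show that the spinors can be scaled so that their generating series is modular. If $E^D(\mathbf Q)$ has generators $P_1,\dots,P_r$ modulo torsion and $\text{Ш}(E^D)[p]=0$, the $D$-th coefficient begins with a multiple of $P_1\wedge\dots\wedge P_r$. When the $p$-Selmer group of $E$ has dimension at most one, we obtain the whole spinor for suitable auxiliary primes, with no restriction on the ranks of the twists. For other $E$ we obtain some of its coordinates. Since pure spinors satisfy quadratic equations, we also find linearly independent forms of weight $3/2$ whose $D$-th coefficients satisfy a quadratic congruence (example 6.4).

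The main point of the proof is that Kolyvagin's derivative construction does not need complex multiplication. It can be carried out at the generic point of a modular curve of non-split Cartan level. This gives one étale cohomology class on that curve, whose values at Heegner divisors are the Kolyvagin classes of all discriminants. The class vanishes on principal divisors, so Borcherds' relations make the Kolyvagin classes into Fourier coefficients. Global duality then identifies the coefficients with spinors.

For a single discriminant, the link between Kolyvagin classes and Selmer groups of high rank goes back to Kolyvagin [K]; see also [H] and [Ki]. The nonvanishing of these classes modulo $p$ is due to Zhang [Z] and to Burungale, Castella, Grossi and Skinner [B-C-G-S], with further cases in [C-S]. Lemma 5.2 is a form of the rigidity of Kolyvagin systems, and its proof follows the method of [M-R] and [H] (see also [Za]). What is new here is the comparison of different discriminants. The description of Selmer groups by isotropic subspaces is emphasized by Poonen and Rains [P-R], and Heegner points on Cartan curves are studied in [K-P]. Over function fields there are cycles for every rank and generating series built from them [Y-Z], [H-S], [F-Y-Z]. Our auxiliary primes play the part of the legs of a shtuka.

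The result falls short of a construction of rational points in higher rank. It is a congruence, the modular forms depend on $k$ and on the auxiliary primes, and we do not compute the unit that multiplies $P_1\wedge\dots\wedge P_r$.

## 2. Spinors.

This section collects the linear algebra we need. Over a field it is classical [C]. Throughout the paper $p\ge5$ is a prime, $k\ge1$, and $R=\mathbf Z/p^k\mathbf Z$.

For a squarefree $n$, let $\nu(n)$ be its number of prime factors. For a prime $\ell$, put $n*\ell=n\ell$ if $\ell\nmid n$ and $n*\ell=n/\ell$ if $\ell\mid n$. Let ${\rm sgn}(n,\ell)$ be $-1$ raised to the number of prime factors of $n$ less than $\ell$. Thus ${\rm sgn}(n*\ell,\ell)={\rm sgn}(n,\ell)$.

Fix a squarefree $M$. Let $W_M=\bigoplus_{\ell\mid M}R^2$, with coordinates $a_\ell,b_\ell$ and bilinear form
$$\langle w,w'\rangle=\sum_{\ell\mid M}\big(a_\ell(w)b_\ell(w')+a_\ell(w')b_\ell(w)\big).$$
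For $n\mid M$, define $F_n\subset W_M$ by $a_\ell=0$ for $\ell\mid n$ and $b_\ell=0$ for $\ell\nmid n$. Put $w[\ell]=a_\ell(w)+b_\ell(w)$. These functions are coordinates on each $F_n$.

The spinor module is the exterior algebra $S_M=\bigwedge F_1$. Ordering the primes by size gives each $s\in S_M$ coordinates $s_n$ for $n\mid M$. A vector $w$ acts on $S_M$ by exterior multiplication with its $a$-part plus contraction with its $b$-part, so that $ww'+w'w=\langle w,w'\rangle$. Define $v_n(s)\in F_n$ by
$$v_n(s)[\ell]={\rm sgn}(n,\ell)\,s_{n*\ell}.$$
In coordinates the action is
$$(ws)_n=\langle w,v_n(s)\rangle.\tag{2.1}$$

**Lemma 2.1.** *Let $L=L^\perp$ be a free submodule of $W_M$, and put $d_n=\dim_{\mathbf F_p}(L\cap F_n)[p]$.*

1. *For $\ell\mid M$, exactly one of $(L\cap F_n)[p]$ and $(L\cap F_{n*\ell})[p]$ contains a $w$ with $w[\ell]\ne0$. The other is the kernel of $w\mapsto w[\ell]$ on it. In particular $d_{n*\ell}=d_n\pm1$, and $d_n=0$ for some $n$.*
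2. *The spinors killed by $L$ form a free module of rank one. If $s$ is a generator, its annihilator in $W_M$ is $L$. The coordinate $s_n$ is a unit exactly when $d_n=0$, and $s_n=0$ unless $\nu(n)\equiv d_1 \bmod 2$.*
3. *We have $v_n(s)\in L\cap F_n$. If $d_n=1$, this module is free with basis $v_n(s)$.*
4. *If $L\cap F_1$ is free with basis $P_1,\dots,P_r$, then $s$ is a unit times $P_1\wedge\dots\wedge P_r$, plus terms of higher degree.*

Proof. Free submodules of $W_M$ are direct summands, so we may identify $L[p]\subset W_M[p]$ with the maximal isotropic subspace $L/p\subset W_M/p$. Over $\mathbf F_p$, the projection of $L\cap(F_n+F_{n*\ell})$ to the plane indexed by $\ell$ is its own orthogonal complement. It is therefore one of the two axes, which gives 1.

Let $t$ be the vector $(1,1)$ in the plane indexed by $\ell$. Then $t^2=1$, conjugation by $t$ exchanges $F_n$ with $F_{n*\ell}$, and $(ts)_n=\pm s_{n*\ell}$. Using these vectors we can move any given $n$ to $1$.

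Suppose $d_1=0$. Then $L$ is the graph $a=Bb$ of an alternating matrix $B$. Let $\omega\in\bigwedge^2F_1$ have contraction $-Bb$ with $b$. Multiplication by $\exp\omega$, whose coordinates are Pfaffians and so involve no denominators, carries contraction with $b$ to the action of $(Bb,b)$. Hence the spinors killed by $L$ are the multiples of $\exp\omega$. This spinor is even, has constant term $1$, and has annihilator $L$. If instead $d_1>0$, a nonzero $w\in L\cap F_1$ satisfies $w\wedge s=0$, so $s_1$ is not a unit. Together with 1 this gives 2.

By (2.1), $v_n(s)\in L^\perp=L$. If $d_n=1$, then $L\cap F_n$ is cyclic and $d_{n*\ell}=0$ for some $\ell$. For that $\ell$ the coordinate $v_n(s)[\ell]$ is a unit, and 3 follows.

In 4, the equations $P_i\wedge s=0$ show that $s=P_1\wedge\dots\wedge P_r\wedge s'$. Applying 1 repeatedly gives an $n$ with $\nu(n)=r$ and $d_n=0$. Then $s_n$ is a unit, so the constant term of $s'$ is a unit. ∎

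## 3. Selmer groups.

We now attach a module of spinors to each twist of $E$.

Let $E/\mathbf Q$ have conductor $N$ and root number $(-1)^\epsilon$, and let $\alpha_\ell$ be its trace of Frobenius at $\ell$. For the rest of the paper we assume:

*the Galois representation on $E[p]$ is surjective, and $p$ divides no Tamagawa number of $E$.*

If $E$ has no complex multiplication, this excludes only finitely many $p$. Put $T=E[p^k]$. Since $p\ge5$, the commutator subgroup of ${\rm Gal}(\bar{\mathbf Q}/\mathbf Q)$ acts on $T$ through the whole of $SL_2(R)$.

Fix $\rho \bmod 2N$ prime to $N$. Let $\mathcal D$ be the set of fundamental discriminants $D<-4$ with $D\equiv\rho^2\bmod 4N$. For $D\in\mathcal D$, every prime factor of $N$ splits in $K=\mathbf Q(\sqrt D)$, the twist $E^D$ has root number $(-1)^{\epsilon+1}$, and
$$H^1(K,T)=H^1(\mathbf Q,E[p^k])\oplus H^1(\mathbf Q,E^D[p^k]).$$

A *Kolyvagin prime* is a prime $\ell\nmid Np$ with $\alpha_\ell\equiv\ell+1\equiv0\bmod p^k$. Let $\mathcal N(E)$ be the set of squarefree products of Kolyvagin primes. Let $\mathcal N(E^D)$ consist of those products whose prime factors are inert in $\mathbf Q(\sqrt D)$. Below, $A$ stands for $E$ or for one of the twists $E^D$.

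Let $\ell$ be a Kolyvagin prime, let $\mathbf Q_{\ell^2}$ be the unramified quadratic extension of $\mathbf Q_\ell$, and fix a root of unity $\zeta_\ell\in\mathbf Q_{\ell^2}$ of order $\ell^2-1$. The Frobenius $\Phi$ at $\ell$ acts on $T$ with eigenvalues $1$ and $-1$. So
$$H^1(\mathbf Q_{\ell^2},T)={\rm Hom}(\mathbf Q_{\ell^2}^\times,T),$$
and a class $c$ amounts to the pair $c(\ell),c(\zeta_\ell)$. The local Tate pairing has the form
$$\psi(c(\ell),c'(\zeta_\ell))-\psi(c(\zeta_\ell),c'(\ell))$$
for a perfect alternating form $\psi$ on $T$. Choose eigenvectors $t^\pm$ of $\Phi$ with $\psi(t^+,t^-)=1$. On the $\pm$ eigenspace of ${\rm Gal}(\mathbf Q_{\ell^2}/\mathbf Q_\ell)$ in $H^1$, define coordinates by
$$c(\ell)=a_\ell(c)\,t^\pm,\qquad c(\zeta_\ell)=b_\ell(c)\,t^\mp .$$
The Tate pairing on this eigenspace is $\pm(ab'+a'b)$, and the unramified classes are those with $b_\ell=0$.

Choose once and for all a square root in $\mathbf F_{\ell^2}$ of each non-square in $\mathbf F_\ell$. When $\ell$ is inert in $\mathbf Q(\sqrt D)$, embed this field in $\mathbf Q_{\ell^2}$ so that $\sqrt D$ reduces to the chosen root. For each $M\in\mathcal N(A)$ we now have a localization map
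$$H^1(\mathbf Q,A[p^k])\longrightarrow W_M .$$
As $A(\mathbf Q)[p]=0$, we identify $H^1(\mathbf Q,A[p])$ with the $p$-torsion of $H^1(\mathbf Q,A[p^k])$.

**Lemma 3.1.** *Let $A_0=E$, and let $A_1,\dots,A_m$ be the twists by distinct elements of $\mathcal D$. Let $\lambda_i$ be a linear form on a finite subspace $V_i\subset H^1(\mathbf Q,A_i[p])$. There are infinitely many primes $\ell\in\bigcap_i\mathcal N(A_i)$ at which every $V_i$ is unramified and $a_\ell|_{V_i}$ is $\lambda_i$ times a nonzero scalar.*

Proof. Let $F$ be generated by $T$ and the square roots of the discriminants. Some central element of ${\rm Gal}(F/\mathbf Q)$ acts as $-1$ on every $A_i[p]$, so restriction to $F$ is injective on each $V_i$. The modules $A_i[p]$ are absolutely irreducible and pairwise non-isomorphic. Hence the evaluation map
$${\rm Gal}(\bar{\mathbf Q}/F)\longrightarrow\bigoplus_i{\rm Hom}(V_i,A_i[p])$$
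is onto. Let $\tau$ be complex conjugation, and let $g$ lie in the group on the left. Almost every prime with Frobenius $\tau g$ is a Kolyvagin prime inert in all the quadratic fields. For such a prime, $a_\ell(c)$ is a coordinate of $c((\tau g)^2)=(1+\tau)c(g)$ on the line $(1+\tau)A_i[p]$. Choose $g$ to give the forms $\lambda_i$, and apply Chebotarev's theorem. ∎

For $M\in\mathcal N(A)$, let ${\rm Sel}^M(A)$ be the group of classes in $H^1(\mathbf Q,A[p^k])$ that come from local points at all places not dividing $M$. Let ${\rm Sel}_n(A)\subset{\rm Sel}^n(A)$ be defined by $a_\ell=0$ for $\ell\mid n$, and put
$$d_n(A)=\dim_{\mathbf F_p}{\rm Sel}_n(A)[p].$$
So ${\rm Sel}_1(A)$ is the usual $p^k$-Selmer group. The Cassels–Tate pairing and the $p$-parity theorem [D-D] show that $(-1)^{d_1(A)}$ is the root number of $A$.

By Poitou–Tate duality, the image $L_M(A)$ of ${\rm Sel}^M(A)$ in $W_M$ is its own orthogonal complement. Call $M$ *large for $A$* if ${\rm Sel}^M(A)\to W_M$ is injective. The kernel lies in the finite group ${\rm Sel}_1(A)$, so by lemma 3.1 every $M$ has a large multiple.

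If $M$ is large, then $L_M(A)$ has order $p^{k\nu(M)}$, and the same duality for $A[p]$ shows that its $p$-torsion has order $p^{\nu(M)}$. It is therefore free. Moreover ${\rm Sel}_n(A)=L_M(A)\cap F_n$ for $n\mid M$. Thus lemma 2.1 applies to the groups ${\rm Sel}_n(A)$.

Define $\Sigma(A)$ to be the module of functions $s:\mathcal N(A)\to R$ such that, for every $M$, the spinor $s|_M=(s_n)_{n\mid M}$ is killed by $L_M(A)$.

**Lemma 3.2.** *The module $\Sigma(A)$ is free of rank one. For every large $M$ it restricts isomorphically onto the spinors killed by $L_M(A)$. For $s\in\Sigma(A)$ and $n\in\mathcal N(A)$ there is a unique $x_n(s)\in{\rm Sel}_n(A)$ with*
$$x_n(s)[\ell]={\rm sgn}(n,\ell)\,s_{n*\ell}\qquad\text{for all primes }\ell\in\mathcal N(A).$$

Proof. Let $M\mid M'$. A class in ${\rm Sel}^M(A)$ has $b_\ell=0$ for $\ell\nmid M$. By (2.1), a spinor killed by $L_{M'}(A)$ therefore restricts to one killed by $L_M(A)$. If $M$ is large, choose $n\mid M$ with $d_n(A)=0$. The coordinate $s_n$ identifies both modules of spinors with $R$, so restriction is an isomorphism. Passing to the limit gives the first two claims. The class $x_n(s)$ is $v_n(s|_M)$ for any large multiple $M$ of $n$. It does not depend on $M$, because localization at a large $M$ is injective. ∎

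Call $M>1$ in $\mathcal N(E)$ *generic* if $d_n(E)=0$ for all $n\mid M$ with $\nu(n)\equiv\epsilon\bmod2$. The other divisors of $M$ then have $d_n(E)=1$.

**Lemma 3.3.** *Suppose $d_1(E)\le1$. Given finitely many $D\in\mathcal D$, there is a generic $M$ that lies in $\mathcal N(E^D)$ and is large for $E^D$, for each of them.*

Proof. We choose all primes by lemma 3.1. If $d_1(E)=0$, any Kolyvagin prime $\ell_1$ is generic. If $d_1(E)=1$, take a prime $\ell_1$ at which ${\rm Sel}_1(E)[p]$ does not vanish.

Suppose $M$ is generic and divisible by $\ell_1$. Choose $\ell$ so that on ${\rm Sel}^M(E)[p]$ the form $a_\ell$ is a nonzero multiple of $c\mapsto c[\ell_1]$. If $n\mid M$ and $\nu(n)\not\equiv\epsilon$, the generator of ${\rm Sel}_n(E)[p]$ is nonzero at $\ell_1$, because $d_{n*\ell_1}(E)=0$. It is then nonzero at $\ell$, so $d_{n\ell}(E)=0$. Hence $M\ell$ is generic.

Lemma 3.1 allows us to require at the same time that $\ell$ shrink each nonzero kernel of ${\rm Sel}^M(E^D)\to W_M$. After finitely many steps these kernels vanish. ∎

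## 4. Kolyvagin classes on modular curves.

Here we construct a class on a modular curve that specializes to the Kolyvagin classes of all discriminants, and we apply Borcherds' theorem to it.

Fix a parametrization $\pi:X_0(N)\to E$ of least degree with $\pi(\infty)=0$. For $n\in\mathcal N(E)$ put
$$O_n=\prod_{\ell\mid n}\mathbf F_{\ell^2},\qquad G_n=O_n^\times/(\mathbf Z/n\mathbf Z)^\times=\prod_{\ell\mid n}G_\ell .$$
The group $G_\ell$ is cyclic of order $\ell+1$, generated by the image $\sigma_\ell$ of $\zeta_\ell$.

Let $Y_n/\mathbf Q$ be the complete modular curve of triples $(\mathcal E,C,\phi)$. Here $(\mathcal E,C)$ is a point of $X_0(N)$, and $\phi:O_n\to\mathcal E[n]$ is an isomorphism of groups taken modulo $(\mathbf Z/n\mathbf Z)^\times$. The quotient $X_n=Y_n/G_n$ classifies pairs $(\mathcal E,C)$ with an action of the ring $O_n$ on $\mathcal E[n]$. It is geometrically connected, because the norm from $O_n^\times$ to $(\mathbf Z/n\mathbf Z)^\times$ is onto.

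Define a morphism $\pi_n\in E(Y_n)$ and an operator $\partial_n\in\mathbf Z[G_n]$ by
$$\pi_n(\mathcal E,C,\phi)=\pi\big(\mathcal E/\langle\phi(1)\rangle,\ \text{image of }C\big),\qquad \partial_n=\prod_{\ell\mid n}\ \sum_{i=1}^{\ell}i\sigma_\ell^i .$$

**Lemma 4.1.** *There is a unique $\xi_n\in H^1_{\text{ét}}(X_n,T)$ whose pullback to $Y_n$ is the Kummer class of $\partial_n\pi_n$.*

Proof. The group $G_\ell$ permutes the $\ell+1$ lines in $\mathbf F_{\ell^2}$ simply transitively. So the sum of the $G_\ell$-translates of $\pi_n$ is $\alpha_\ell\pi_{n/\ell}$, and
$$(\sigma_\ell-1)\partial_n\pi_n=\partial_{n/\ell}\big((\ell+1)\pi_n-\alpha_\ell\pi_{n/\ell}\big)\in p^kE(Y_n).$$
The Kummer class is therefore invariant under $G_n$. The field of constants of $Y_n$ is abelian over $\mathbf Q$, so $H^0(Y_n,T)=0$. By the Hochschild–Serre sequence, the class descends uniquely over the open set where $Y_n\to X_n$ is étale.

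This cover is unramified at the cusps, since no $G_\ell$ contains a nontrivial unipotent element. Its other ramification indices divide 6 and so are prime to $p$. The descended class is thus unramified everywhere, and it extends uniquely to $X_n$. ∎

For a closed point $x$ of $X_n$, put
$$\xi_n(x)={\rm Cor}_{\mathbf Q(x)/\mathbf Q}\,x^*\xi_n\in H^1(\mathbf Q,T),$$
and extend this linearly to divisors.

**Lemma 4.2.** *Let $z$ be a divisor on $X_n$ defined over $\mathbf Q$. If a nonzero multiple of $z$ is linearly equivalent to a divisor supported at the cusps, then $\xi_n(z)=0$.*

Proof. For a nonconstant function $f$ on $X_n$, the class $f_*\xi_n$ lies in $H^1(\mathbf P^1_{\mathbf Q},T)=H^1(\mathbf Q,T)$. Its values at $0$ and $\infty$ agree, so $\xi_n({\rm div}f)=0$.

Choose a prime $b\equiv1\bmod Nnp$ whose Frobenius acts as $-1$ on $E[p]$. Then $\alpha_b-b-1$ is a unit of $R$. The Hecke correspondence $T_b$ commutes with $G_n$ and multiplies $\pi_n$ by $\alpha_b$. By the uniqueness in lemma 4.1, it multiplies $\xi_n$ by $\alpha_b$.

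The operator $\eta=T_b-b-1$ kills the cusps, so the class of $\eta z$ is a rational torsion point of the Jacobian. Rational torsion injects into the reduction modulo $b$, where the Eichler–Shimura relation shows that $\eta$ kills it. Hence $\eta^2z$ is principal, and $(\alpha_b-b-1)^2\xi_n(z)=0$. ∎

Let $D<0$ satisfy $D\equiv\rho^2\bmod4N$, and suppose $D$ is a non-square modulo each $\ell\mid n$. Our choice of square roots gives an element $\sqrt D\in O_n$ that depends only on $D \bmod n$. Define $y_n(D)$ to be the divisor on $X_n$ that counts points together with an endomorphism $\theta$ of $\mathcal E$ such that

- $\theta^2=D$;
- $(\theta-\rho)/2$ is an endomorphism that kills $C$;
- $\theta$ acts on $\mathcal E[n]$ as $\sqrt D\in O_n$.

Elliptic points get the usual weights $1/2$ and $1/3$. This divisor is defined over $\mathbf Q$.

Let $c$ be a function from a subset of $\mathcal D$ to an $R$-module $B$. We call $c$ *modular* if there are finitely many cusp forms $\sum_m c_i(m)q^m$ of weight $3/2$ on a congruence subgroup, with integer coefficients, and elements $\beta_i\in B$, such that
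$$c(D)=\sum_ic_i(|D|)\,\beta_i$$
throughout the subset.

**Theorem 4.3.** *For each $n\in\mathcal N(E)$, the function $D\mapsto\xi_n(y_n(D))$ is modular on the set of $D\in\mathcal D$ with $n\in\mathcal N(E^D)$. The congruence subgroup depends only on $N$ and $n$.*

Proof. We use the following case of [B, theorem 4.5], combined with the rationality theorem of [McG]. For an even lattice of signature $(2,1)$, take the Heegner divisors attached to the cosets of the lattice in its dual. Their classes, in the rational divisor class group modulo cusps, are the coefficients of a vector valued cusp form of weight $3/2$. The constant term vanishes because the modular form $\Delta$ has no zeros in the upper half plane.

Let $\Lambda'$ be the lattice of integral binary forms $[u,v,w]$ with $N\mid u$, and let $\Lambda$ be the sublattice with $2N\mid v$. With the norm $(v^2-4uw)/2N$, these are the lattice of [B, example 5.1] and its dual.

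Fix a class $\delta\bmod n$ that is a non-square modulo each $\ell\mid n$. Choose $Q_0\in\Lambda'$ with middle coefficient congruent to $\rho\bmod2N$ and discriminant congruent to $\delta \bmod n$. Uniformize $X_n$ by
$$\tau\longmapsto\big(\mathbf C/(\mathbf Z\tau+\mathbf Z),\ \langle1/N\rangle\big),$$
where $\sqrt\delta\in O_n$ acts through the map $1\mapsto v+2u\tau$, $\tau\mapsto-2w-v\tau$, with $[u,v,w]=Q_0$.

The endomorphisms $\theta$ in the definition of $y_n(D)$ are then the numbers $2u\tau+v$, where $u\tau^2+v\tau+w=0$ and $[u,v,w]$ is a form of discriminant $D$ in $Q_0+n\Lambda$. So for $D\equiv\delta\bmod n$, the divisors $y_n(D)$ pull back to the Heegner divisors of one coset of the even lattice $n\Lambda$. Apply Borcherds' theorem and push forward to $X_n$. We find that
$$\sum_{D\equiv\delta\ (n)}y_n(D)\,q^{|D|}$$
is a cusp form with values in $\Pi\otimes\mathbf Q$, where $\Pi$ is ${\rm Pic}(X_n)$ modulo the classes described in lemma 4.2.

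By the Mordell–Weil theorem $\Pi$ is free of finite rank, and six times each coefficient lies in $\Pi$. By lemma 4.2, $\xi_n$ is a homomorphism on $\Pi$. Expand the series in a basis of $\Pi$, apply $\xi_n$, and sum over $\delta$. ∎

## 5. Selmer groups as Fourier coefficients.

We now identify the coefficients in theorem 4.3 with spinors, which gives the main theorem 5.3.

Fix $D\in\mathcal D$. A *Kolyvagin system* will mean a family $(\kappa_n)$, indexed by $\mathcal N(E^D)$, with the following properties:

- $\kappa_n\in{\rm Sel}_n(E)$ if $\nu(n)\not\equiv\epsilon\bmod2$;
- $\kappa_n\in{\rm Sel}_n(E^D)$ if $\nu(n)\equiv\epsilon\bmod2$;
- $\kappa_n[\ell]=\kappa_{n*\ell}[\ell]$ for every prime $\ell\in\mathcal N(E^D)$.

Let $H$ be the Hilbert class field of $K=\mathbf Q(\sqrt D)$. The divisor $y_n(D)$ is a single closed point with residue field $H$. Let $x\in X_n(H)$ be a point of it at which $\theta$ acts on the Lie algebra as $\sqrt D$. Put
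$$\kappa_n(D)={\rm Cor}_{H/K}\,x^*\xi_n\in H^1(K,T).$$

**Lemma 5.1.** *The $\kappa_n(D)$ are Kolyvagin's derivative classes. After multiplication by signs depending only on $\nu(n)$, they form a Kolyvagin system.*

Proof. By complex multiplication, the fibre of $Y_n$ over $x$ is the spectrum of the ring class field $K_n$ of conductor $n$, and ${\rm Gal}(K_n/H)=G_n$. The local reciprocity map at $\ell$ sends $\zeta_\ell$ to $\sigma_\ell^{\pm1}$, with a sign that depends only on conventions. The morphism $\pi_n$ specializes to a Heegner point of conductor $n$. Since $E(K_n)[p]=0$, lemma 4.1 specializes to Kolyvagin's definition of his classes [G, section 4].

We use three standard properties of these classes ([G, propositions 5.4 and 6.2], [M, section 4], [H, section 1.7]).

(i) Complex conjugation acts on $\kappa_n(D)$ as $(-1)^{\nu(n)+\epsilon+1}$.

(ii) At places not dividing $n$, the class comes from a local point. (Its image in $H^1(K_v,E)$ is split by an unramified extension, and the Tamagawa numbers are prime to $p$.) At $\ell\mid n$, it vanishes over the completion of $K_n$. As $\ell$ is a norm from that completion, this gives $a_\ell=0$.

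(iii) Suppose $\ell\nmid n$, and let $\kappa_n(D)$ be locally at $\ell$ the Kummer class of a point with reduction $Q$. Then
$$\kappa_{n\ell}(D)(\zeta_\ell)=\pm\frac{\alpha_\ell-(\ell+1)\Phi}{p^k}\,Q,$$
again with a sign depending only on conventions.

Write $Q=p^kQ'$, so that $\kappa_n(D)(\ell)=(\Phi^2-1)Q'$. The equation $\Phi^2-\alpha_\ell\Phi+\ell=0$ gives
$$\alpha_\ell-(\ell+1)\Phi=-\ell\,\Phi^{-1}(\Phi^2-1).$$
On $T$ we have $-\ell\Phi^{-1}=\Phi$. So (iii) says that $\kappa_{n\ell}(D)(\zeta_\ell)=\pm\Phi\,\kappa_n(D)(\ell)$. In the coordinates of section 3 this reads $\kappa_{n\ell}(D)[\ell]=\pm\kappa_n(D)[\ell]$, and by (i) the sign depends only on the parity of $\nu(n)$. These signs can be absorbed as stated. ∎

From now on $\kappa_n(D)$ includes these signs. Fix a generator $e$ of $\Sigma(E)$ and write $x_n=x_n(e)$. By lemma 2.1, $e$ is supported on $\nu(n)\equiv\epsilon$, and the elements of $\Sigma(E^D)$ are supported on the other parity.

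**Lemma 5.2.** *Every Kolyvagin system has the form*
$$\kappa_n=\begin{cases}s_n\,x_n&\text{if }\nu(n)\not\equiv\epsilon,\\ e_n\,x_n(s)&\text{if }\nu(n)\equiv\epsilon,\end{cases}\tag{5.1}$$
*for a unique $s\in\Sigma(E^D)$.*

Proof. Lemma 3.2 shows that (5.1) defines a Kolyvagin system.

Call $n$ a *core* if $d_n(E)+d_n(E^D)=1$. The two dimensions always have opposite parity. By lemmas 3.1 and 2.1, we can adjoin a prime to $n$ so that each nonzero dimension falls by one, while a zero dimension becomes one. Repeating this produces a core.

At a core, parity shows that $\kappa_n$ belongs to the nonzero one of the two groups ${\rm Sel}_n$. By lemma 2.1, formula (5.1) maps $\Sigma(E^D)$ isomorphically onto that group. It therefore suffices to show that a system vanishing at one core is zero. If it is not, multiply it by a power of $p$ to get a nonzero system $\kappa$ killed by $p$. We show that such a system is nonzero at every core. All classes below are $p$-torsion.

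Suppose $\kappa_n\ne0$. Let $A$ be the curve to which $\kappa_n$ belongs and $A'$ the other one. Choose $\ell\nmid n$ with $\kappa_n[\ell]\ne0$. If $d_n(A')>0$, we can also require ${\rm Sel}_n(A')[p]$ to be nonzero at $\ell$. Then all of ${\rm Sel}_{n\ell}(A')[p]$ vanishes at $\ell$, contradicting $\kappa_{n\ell}[\ell]\ne0$. Hence $d_n(A')=0$. The same argument applied to $\kappa_{n\ell}$ gives $d_{n\ell}(A)=0$. So $d_n(A)=1$, and $n$ is a core.

Now let $n$ be any core, with generator $c$. If $c[\ell]\ne0$, then $n*\ell$ is a core whose generator is also nonzero at $\ell$. In this case $\kappa_n\ne0$ if and only if $\kappa_{n*\ell}\ne0$, and we say that $n$ and $n*\ell$ are adjacent. It remains to join any two cores $n$ and $n'$ by a chain of adjacent cores. We use induction on the number of primes dividing exactly one of them.

Let $\ell_0$ be such a prime, and let $c,c'$ be the generators at $n,n'$. Let $A'$ be the curve with $d_n(A')=0$, and let $c_0$ generate the line ${\rm Sel}_{n*\ell_0}(A')[p]$. Choose $\ell\nmid nn'$ at which $c$, $c'$ and $c_0$ are all nonzero. Then $n\ell$ is adjacent to $n$, and $n'\ell$ to $n'$.

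The generator $c_1$ at $n\ell$ belongs to $A'$. The local conditions satisfied by $c_0$ and $c_1$ differ only at $\ell$ and $\ell_0$, and their Tate pairing for $A'[p]$ is nonzero at $\ell$. By reciprocity it is nonzero at $\ell_0$, so $c_1[\ell_0]\neq0$. Thus $(n\ell)*\ell_0$ is adjacent to $n\ell$. It differs from $n'\ell$ in one prime fewer than $n$ differs from $n'$, which completes the induction. ∎

Say that $D$ is *primitive* if, for $k=1$, some $\kappa_n(D)$ is nonzero. The refined form of Kolyvagin's conjecture predicts this when $p\nmid N$. Under our standing assumptions, [B-C-G-S] proves that $D$ is primitive whenever $E$ has good ordinary reduction at $p$, $D$ is odd, and $p$ splits in $\mathbf Q(\sqrt D)$. Other cases are proved in [Z] and [C-S].

**Theorem 5.3.** *For each $D\in\mathcal D$ there is a unique $s(D)\in\Sigma(E^D)$ for which (5.1) gives the classes $\kappa_n(D)$. These spinors have the following properties.*

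1. *If $d_n(E)=1$, then $D\mapsto s_n(D)\in R$ is modular on the set of $D$ with $n\in\mathcal N(E^D)$.*
2. *If $M$ is generic, there is a cusp form of weight $3/2$ modulo $p^k$, with values in $S_M$, whose coefficient of $q^{|D|}$ is $s(D)|_M$ for every $D\in\mathcal D$ with $M\in\mathcal N(E^D)$.*
3. *Suppose $D$ is primitive. Then $s(D)$ generates $\Sigma(E^D)$. The spinor $s(D)|_M$ is nonzero modulo $p$ exactly when $M$ is large for $E^D$, and in that case localization gives isomorphisms*
$${\rm Sel}^M(E^D)\cong\{w\in W_M: w\,s(D)|_M=0\},\qquad {\rm Sel}_1(E^D)\cong\{w\in F_1:w\wedge s(D)|_M=0\}.$$

Proof. Existence and uniqueness follow from lemmas 5.1 and 5.2.

If $d_n(E)=1$, then $\nu(n)\not\equiv\epsilon$, and
$$\xi_n(y_n(D))=\pm{\rm Cor}_{K/\mathbf Q}\,\kappa_n(D)=\pm2\,s_n(D)\,x_n .$$
Neither the sign nor $x_n$ depends on $D$. By lemma 2.1, $x_n$ generates a free $R$-module. Since $R$ is self-injective, some linear form on $H^1(\mathbf Q,T)$ takes the value 1 on $x_n$. Applying it to theorem 4.3 gives 1.

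If $M$ is generic, each $n\mid M$ has either $d_n(E)=1$ or $\nu(n)\equiv\epsilon$. In the second case $s_n(D)=0$ for all $D$. So 2 follows from 1.

For 3, choose a core $n\in\mathcal N(E^D)$. It is also a core for $k=1$. By lemma 5.2 for $k=1$, the reduction of $\kappa_n(D)$ modulo $p$ is nonzero. So $s(D)$ is not divisible by $p$, and it generates $\Sigma(E^D)$. If $M$ is not large, then $d_n(E^D)>0$ for every $n\mid M$, and no coordinate of $s(D)|_M$ is a unit. If $M$ is large, the remaining claims follow from lemmas 3.2 and 2.1. ∎

## 6. Examples.

We spell out some cases of theorem 5.3. On rational points of $A$, the coordinate $a_\ell$ is the reduction map to $A(\mathbf F_\ell)/p^k\cong R$.

**Example 6.1.** Suppose $E$ has rank one and $\text{Ш}(E)[p]=0$. Then $x_1$ generates $E(\mathbf Q)/p^k$, and the Heegner point of discriminant $D$ is $s_1(D)x_1$. The case $n=1$ of the theorem is the modularity statement of [G-K-Z], reduced modulo $p^k$. Under the same hypotheses, the other coordinates of $s(D)$ are what remains when this Heegner point vanishes.

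**Example 6.2.** Suppose $E(\mathbf Q)$ has rank $r\ge2$, with generators $P_1,\dots,P_r$ modulo torsion, and $\text{Ш}(E)[p]=0$. Let $n=\ell_1\cdots\ell_{r-1}$ be such that the matrix $(a_{\ell_j}(P_i))$ has rank $r-1$ modulo $p$. Then $d_n(E)=1$, and up to a unit $x_n$ is the point
$$\det\begin{pmatrix}P_1&\cdots&P_r\\ a_{\ell_1}(P_1)&\cdots&a_{\ell_1}(P_r)\\ \vdots&&\vdots\\ a_{\ell_{r-1}}(P_1)&\cdots&a_{\ell_{r-1}}(P_r)\end{pmatrix}\in E(\mathbf Q)/p^k.$$
Indeed this point lies in ${\rm Sel}_n(E)$ and has order $p^k$.

So although every Heegner point of $E$ is torsion, the Heegner divisors of $X_n$ map to a line in $E(\mathbf Q)/p^k$, and their positions on it are coefficients of a cusp form of weight $3/2$. If $D$ is primitive and $d_1(E^D)<r$, the construction of cores in lemma 5.2 gives an $n$ of this kind for which $s_n(D)$ is a unit. The coordinate $s_1(D)$ is defined here too, but our method does not show that it is modular.

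**Example 6.3.** Suppose $d_1(E)\le1$. By the theorems of Gross–Zagier and Kolyvagin, this holds for all but finitely many $p$ when $E$ has analytic rank at most one. Let $D$ be primitive, let $E^D(\mathbf Q)$ have generators $P_1,\dots,P_r$ modulo torsion, and suppose $\text{Ш}(E^D)[p]=0$. By lemma 2.1 there is a unit $u_D\in R$ such that
$$s_n(D)=0\quad\text{if }\nu(n)<r,\qquad s_{\ell_1\cdots\ell_r}(D)=u_D\det\big(a_{\ell_j}(P_i)\big)\quad\text{if }\ell_1<\dots<\ell_r .$$
The unit does not depend on the primes $\ell_j$. Thus for large $M$ the rank of $E^D$ is the lowest degree occurring in the Fourier coefficient $s(D)|_M$, and the terms of that degree are the Plücker coordinates of the Mordell–Weil group modulo the auxiliary primes. By lemma 3.3, a single modular form does this for any given finite set of such twists, whatever their ranks.

**Example 6.4.** Let $E$ be as in example 6.1, and let $M=\ell_1\ell_2\ell_3\ell_4$ be generic, with the primes in increasing order. Index the eight even components of the modular form by subsets of $\{1,2,3,4\}$. The class $x_{\ell_1}(s(D))$ kills $s(D)|_M$. Writing out (2.1) for this class at $n=\ell_2\ell_3\ell_4$ gives
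$$s_\emptyset(D)\,s_{1234}(D)\equiv s_{12}(D)s_{34}(D)-s_{13}(D)s_{24}(D)+s_{14}(D)s_{23}(D)\pmod{p^k}$$
for every $D\in\mathcal D$ with $M\in\mathcal N(E^D)$. No primitivity is needed.

This congruence need not come from a linear relation. Suppose $s_\emptyset(D)$ is a unit for eight discriminants, and label them $D_I$ by the even subsets $I$. Choose a perfect matching of each $I$. When the primes are chosen one at a time as in lemma 3.3, lemma 3.1 lets us arrange that $s_{ij}(D_I)$ is a unit exactly when $\{i,j\}$ belongs to the matching of $I$. Then $s_I(D_I)$ is a unit, and $s_J(D_I)\equiv0\bmod p$ unless $J\subset I$. So the eight cusp forms are linearly independent modulo $p$.
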